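\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\n}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\deln}{\partial_{\n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Pure phases for strongly degenerate mobilities]{Finite-time formation of pure phases in Cahn--Hilliard models with strongly degenerate mobility in three dimensions}
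\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35K65, 35B44, 35C06, 35Q35, 76T06}
\keywords{Cahn--Hilliard equation, thin-film equation, degenerate mobility, separation property, self-similar blow-up, bulk-surface interaction.}

\begin{abstract}
By a classical argument of Bernis and Friedman, a sufficiently degenerate mobility keeps one-dimensional solutions of thin-film and Cahn--Hilliard equations away from the degeneracy for all time. We prove that this principle is false in three dimensions. For every sufficiently large $n$, the Cahn--Hilliard equation with mobility $(1-\phi^2)^n$ and Flory--Huggins potential has smooth, strictly separated solutions which reach a pure phase in finite time and form a cusp. Their initial data are dense in the energy space. The same holds for strongly singular power-law potentials and for the thin-film equation, and the singularity also occurs in a bulk-surface Navier--Stokes--Cahn--Hilliard system. The proof rests on the construction of an exact self-similar solution. It is not computer-assisted.
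\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the breakdown of classical solutions to the Cahn--Hilliard equation
\begin{subequations}\label{CH}
\begin{alignat}{2}
&\partial_t\phi=\Div(m(\phi)\nabla\mu),\qquad \mu=-\Delta\phi+F'(\phi)&&\qquad\text{in }\Om\times(0,T),\\
&\deln\phi=\deln\mu=0&&\qquad\text{on }\Ga\times(0,T).
\end{alignat}
\end{subequations}
Here $\Om\subset\R^3$ is a bounded domain with boundary $\Ga$ and outer normal $\n$. The phase-field $\phi$ is the difference of the concentrations of two materials, so that $\phi=\pm1$ are the pure phases, and $\mu$ is the chemical potential. Our model case is the degenerate mobility and the Flory--Huggins potential
\begin{equation}\label{model}
m(s)=(1-s^2)^n,\qquad F(s)=\tfrac\Theta2\big[(1+s)\ln(1+s)+(1-s)\ln(1-s)\big]-\tfrac{\Theta_c}2s^2,
\end{equation}
with $\Theta,\Theta_c>0$. Near the pure phase $\phi=1$, the leading part of the equation for $u=1-\phi$ is, up to a constant factor, the thin-film equation
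\begin{equation}\label{TF}
\partial_tu+\Div(u^n\nabla\Delta u)=0 .
\end{equation}

System \eqref{CH} is the core of many diffuse interface models for two-phase flows. One of them is the bulk-surface Navier--Stokes--Cahn--Hilliard model of Knopf and Stange \cite{KS},
\begin{subequations}\label{NSCH}
\begin{alignat}{2}
&\partial_t(\rho(\phi)\bv)+\Div\big(\bv\otimes(\rho(\phi)\bv+\mathbf J)-2\nu_\Om(\phi)\mathbf D\bv\big)+\nabla p=\mu\nabla\phi&&\quad\text{in }\Om,\label{NS1}\\
&\partial_t(\sigma(\psi)\bw)+\Div_\Ga\big(\bw\otimes(\sigma(\psi)\bw+\mathbf K)-2\nu_\Ga(\psi)\mathbf D_\Ga\bw\big)+\nabla_\Ga q=\theta\nabla_\Ga\psi+\mathbf f_\Ga&&\quad\text{on }\Ga,\label{NS2}\\
&\partial_t\phi+\Div(\phi\bv)=\Div(m(\phi)\nabla\mu),\qquad\mu=-\Delta\phi+F'(\phi)&&\quad\text{in }\Om,\\
&\partial_t\psi+\Div_\Ga(\psi\bw)=\Div_\Ga(m_\Ga(\psi)\nabla_\Ga\theta)-\beta m(\phi)\deln\mu&&\quad\text{on }\Ga,\\
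&\theta=-\Delta_\Ga\psi+G'(\psi)+\alpha\deln\phi&&\quad\text{on }\Ga,\\
&K\deln\phi=\alpha\psi-\phi,\qquad Lm(\phi)\deln\mu=\beta\theta-\mu&&\quad\text{on }\Ga.
\end{alignat}
\end{subequations}
The bulk and surface velocities $\bv$ and $\bw=\bv|_\Ga$ are divergence-free, and $\bv\cdot\n=0$. The functions $\psi$ and $\theta$ are the surface phase-field and its chemical potential, $\rho,\sigma$ are densities, $\nu_\Om,\nu_\Ga$ are viscosities, and $\mathbf J,\mathbf K$ are diffusive mass fluxes. The force $\mathbf f_\Ga$ describes friction and the exchange of momentum, and it vanishes if the fluids are at rest.

A solution is called \emph{strictly separated} if $\sup|\phi|<1$. Smooth, strictly separated solutions of \eqref{CH} conserve mass and satisfy the energy and entropy laws
\[
\frac{d}{dt}\int_\Om\tfrac12|\nabla\phi|^2+F(\phi)=-\int_\Om m(\phi)|\nabla\mu|^2,\qquad
\frac{d}{dt}\int_\Om\Xi(\phi)=-\int_\Om|\Delta\phi|^2+F''(\phi)|\nabla\phi|^2,
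\]
where $\Xi''=1/m$. For $n>2$, the entropy density $\Xi(s)$ grows like $(1-s)^{2-n}$ as $s\to1$. In one dimension, the energy controls $\phi$ in $C^{1/2}$, and a function of this class that attains the value $1$ has infinite entropy if $n\ge4$. Hence a strong degeneracy of the mobility yields separation and global classical solutions. The question addressed here is whether a sufficiently large $n$ has the same effect in three dimensions.

\medskip
\noindent\textbf{Related literature.}
For non-degenerate mobilities, the two-dimensional theory is well developed. Uniqueness, regularization and separation for \eqref{CH} were proved in \cite{CGGG}. The starting point of the present work is the paper of Stange \cite{St}, which establishes global strong well-posedness of \eqref{NSCH} in two dimensions for non-degenerate mobilities and identifies separation as the main obstacle in three. In three dimensions with constant mobility, separation is known for sufficiently singular power-law potentials \cite{LP}. For the logarithmic potential, it is listed as an open problem in \cite{GP}.

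For degenerate mobilities, the one-dimensional argument above is due to Bernis and Friedman \cite{BF}, and the range of exponents was later enlarged \cite{BBDK,BBD}. In higher dimensions, global weak solutions were constructed in \cite{EG,Gr,DGG}; see also \cite{ADG} for the coupling with the Navier--Stokes equations and \cite{CGR} for a recent contribution. For large $n$, the entropy method shows that the pure phases occupy a null set, and that they are absent at almost every time. Separation at all positive times was obtained in \cite{SZ} for related equations with singular potentials and a viscous regularization. For radial solutions with strongly degenerate mobility, the formal analysis in \cite{PM} describes a touchdown in infinite time. To our knowledge, it was not known in any dimension $d\ge2$ whether a large exponent $n$ excludes singularities in finite time.

\medskip
\noindent\textbf{Goals and novelties of the paper.}
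We show that in three dimensions the answer is negative for \emph{all} sufficiently large $n$. Smooth solutions of \eqref{CH} reach a pure phase in finite time at a prescribed point, and the initial data for which this happens are dense in the energy space. Replacing the logarithm by a potential with $F''(s)\sim(1-s)^{-n}$ does not prevent this. Since such potentials do enforce separation for constant mobility, it is the degeneracy of the mobility that produces the singularity. The same singularity occurs for \eqref{NSCH}.

The main step is the construction of a positive self-similar solution of \eqref{TF} which vanishes at one point in finite time. It describes a small region of low mobility that is closed by an advancing front. The oscillating precursor of the front lowers the value at the center at an exponentially small rate. A second exponentially small rate is imposed by the far field. These two rates can be matched provided that the slope $s$ of a universal traveling wave exceeds $3/2$, and an elementary argument gives $s^3>4$.

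Several ingredients have precedents. Traveling waves with oscillating precursors are studied in \cite{TS,BKO}, and the functional in Appendix~\ref{App:Front} is of the type used in \cite{BS}. The self-similar closing of holes in capillary films is analyzed in \cite{Zh}. For rupture driven by an attractive potential, the selection of self-similar profiles by exponentially small oscillations was derived formally in \cite{CTW}. Passing from an exact profile to localized solutions by adjusting finitely many parameters is a standard idea in blow-up theory; see, e.g., \cite{CRS}.

\medskip
\noindent\textbf{Structure of this paper.}
Notation, tools and assumptions are collected in Section~\ref{Sec:Setting}, and the results are stated in Section~\ref{Sec:Main}. Section~\ref{Sec:Profile} contains the construction of the profile. In Section~\ref{Sec:Blowup}, we deduce the results for \eqref{CH} and \eqref{NSCH}. The two appendices treat the traveling wave and the linearized thin-film equation.

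\section{Mathematical setting}\label{Sec:Setting}

\subsection{General notation and function spaces}
We write $\jp y=(1+|y|^2)^{1/2}$, and $f\asymp g$ if $f/g$ lies between two positive constants. Radial functions on $\R^3$ are identified with functions of the radius $r$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. On a space-time cylinder, $W^{4,1}_8$ is the space of functions whose time derivative and spatial derivatives up to order four belong to $L^8$. Finally,
\[
\omega=e^{i\pi/3},\qquad B(X_1,X_2,X_3)=(X_2,X_3,-X_1).
\]
The matrix $B$ has the eigenvalues $-1,\omega,\bar\omega$.

\subsection{Important tools}
The first lemma combines Levinson's theorem \cite[Chapter~3]{CL} with the roughness of exponential dichotomies \cite{Co}.

\begin{lemma}\label{Lem:ODE}
Let $B_1$ be a continuous $3\times3$ matrix function on $[\tau_*,\infty)$, $\tau_*>0$, that tends to zero at infinity.
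\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item If $f$ is continuous and $f=O(\tau^c)$ for some $c\in\R$, then $X'=(B+B_1)X+f$ has a solution $X=O(\tau^c)$, and every polynomially bounded solution obeys this bound. For $f=0$, these solutions form a one-dimensional space.
\item If $B_1=\tau^{-1}D$ with a constant diagonal matrix $D$, then the homogeneous system has a basis of solutions $\tau^{\operatorname{tr}D/3}e^{\nu\tau}\big((1,\nu,\nu^2)+o(1)\big)$, where $\nu^3=-1$.
\end{enumerate}
\end{lemma}

The next lemma is part of the $L^p$-theory of parabolic equations; see \cite{DHP}.

\begin{lemma}\label{Lem:Par}
Let $\Om\subset\R^3$ be smooth and bounded, and let $\mathcal L=\partial_t+a\Delta^2+\sum_{|\iota|\le3}a_\iota\partial^\iota$ on $Q=\Om\times(-T_0,0)$, with $a$ continuous and positive on $\overline Q$ and $a_\iota\in L^\infty(Q)$. For $f\in L^8(Q)$, the equation $\mathcal L\varphi=f$ has a unique solution $\varphi\in W^{4,1}_8(Q)$ with $\varphi(-T_0)=0$ and $\deln\varphi=\deln\Delta\varphi=0$.

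The spatial derivatives up to order three of functions in $W^{4,1}_8(Q)$ are H\"older continuous on $\overline Q$. If $\Om$ is a ball, then $\varphi\mapsto(\partial_r^i\varphi|_\Ga)_{i=0}^3$ maps the radial functions in $W^{4,1}_8(Q)$ onto $\prod_{i=0}^3W^{s_i,8}(-T_0,0)$, where $s_i=\frac{31}{32}-\frac i4$.
\end{lemma}

We also use the corresponding interior estimates, parabolic Schauder theory, and the theorem of Graves \cite{Gra}: a $C^1$ map between Banach spaces whose derivative at a point is surjective maps neighborhoods of this point onto neighborhoods of its image.

\subsection{Assumptions}
\begin{enumerate}[label=\textbf{(A\arabic*)},leftmargin=*]
\item\label{A1} $\Om\subset\R^3$ is a bounded domain with smooth boundary.
\item\label{A2} The mobility has the form $m(1-u)=u^nb(u)$ with a positive function $b\in C^\infty([0,2))$.
\item\label{A3} $F\in C^\infty(-1,1)$, and $h(u)\coloneqq m(1-u)F''(1-u)$ satisfies $\sup_{0<u<1}u^i|h^{(i)}(u)|<\infty$ for $0\le i\le3$.
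\end{enumerate}
These assumptions cover \eqref{model} for $n\ge1$. They also cover polynomial potentials, potentials with $F''(s)=(1-s^2)^{-l}-\Theta_c$ and $l\le n$, and equation \eqref{TF}, for which $b=1$ and $F=0$.

\section{Main results}\label{Sec:Main}

Our first theorem shows that separation can be lost in finite time.

\begin{theorem}\label{Thm:CH}
There exists $n_0>2$ such that, for every real $n\ge n_0$, there is $k\in(0,1)$ with the following property. Assume \ref{A1}--\ref{A3}. Let $x_0\in\Om$ and $\delta>0$, and let $\bar\phi\in H^1(\Om)$ satisfy $|\bar\phi|\le1$. Then there are $T\in(0,\delta)$ and a solution $\phi\in C^\infty(\overline\Om\times[0,T))$ of \eqref{CH} with $|\phi|<1$ and $\|\phi(0)-\bar\phi\|_{H^1(\Om)}<\delta$, such that
\begin{equation}\label{rate}
1-\phi(x,t)\asymp\Big(|x-x_0|+(T-t)^{\frac1{4-k}}\Big)^{k/n}\qquad\text{on }\overline\Om\times[0,T).
\end{equation}
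In particular, $\phi(x_0,t)\to1$ and $\|\nabla\phi(t)\|_{L^\infty(\Om)}\to\infty$ as $t\nearrow T$.
\end{theorem}

The second theorem concerns the bulk-surface model.

\begin{theorem}\label{Thm:NSCH}
Let $n\ge n_0$, let $\Om\subset\R^3$ be a ball with center $x_0$, and assume \ref{A2}--\ref{A3}. Let $K,L\in(0,\infty]$, $\alpha,\beta\in\R$, $G\in C^\infty(-1,1)$ and $F'(0)=G'(0)=0$. Then, for arbitrary densities, viscosities and surface mobility, \eqref{NSCH} has a smooth solution on some interval $[0,T)$ with $\bv=0$, $\bw=0$, $|\phi|<1$ and $|\psi|<1$, for which \eqref{rate} holds.
\end{theorem}

Both results are consequences of the following existence theorem.

\begin{theorem}\label{Thm:Profile}
There exists $n_0>2$ such that, for every real $n\ge n_0$, there are $k\in(0,1)$ and a positive radial function $U\in C^\infty(\R^3)$ which, with $\kappa=k/n$, satisfies
\begin{gather}
y\cdot\nabla U-\kappa U+\Div(U^n\nabla\Delta U)=0\quad\text{in }\R^3,\label{profile}\\
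\lim_{|y|\to\infty}|y|^{-\kappa}U(y)\in(0,\infty),\qquad|\nabla^iU(y)|\le C_i\jp y^{\kappa-i}\quad(i\ge0).\label{symbol}
\end{gather}
Hence, with $z=4-k$ and $\lambda(t)=(z|t|)^{1/z}$, the function
\begin{equation}\label{ustar}
u_*(x,t)=\lambda(t)^\kappa\,U\big(x/\lambda(t)\big)
\end{equation}
is a positive solution of \eqref{TF} on $\R^3\times(-\infty,0)$ that converges to a multiple of $|x|^\kappa$ as $t\nearrow0$.
\end{theorem}

\begin{remark}
The solutions in Theorems~\ref{Thm:CH} and~\ref{Thm:NSCH} are asymptotically self-similar, with profile $U$. Since $k<1$, their energy and entropy stay bounded up to time $T$. The final state is not H\"older continuous with any exponent larger than $\kappa<1/n$.
\end{remark}

\begin{remark}
The threshold $n_0$ is not explicit, and we do not claim that the singularity is stable. The construction uses that the harmonic function $1/r$ is bounded at infinity, and it does not apply in two dimensions. It also leaves open the separation problem for constant mobility and the logarithmic potential.
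\end{remark}

\section{Existence of a self-similar profile}\label{Sec:Profile}

Set $\eps=1/n$, $U=1+\eps W$ and $M=U^n$. For radial functions, \eqref{profile} is equivalent to
\begin{equation}\label{sys}
W'=\frac g{r^2},\qquad g'=r^2P,\qquad P'=\frac\Phi{r^2M},\qquad\Phi'=kr^2U-rg .
\end{equation}
Here $P=\Delta W$, and $\Phi$ is the flux. Note that $M=e^W(1+o(1))$ if $\eps W^2\to0$. Equation \eqref{profile} is invariant, with the same $k$, under the scaling
\begin{equation}\label{scaling}
U(r)\mapsto U_2\,U(r/\ell),\qquad \ell^4=U_2^n .
\end{equation}

The following picture guides the proof. In a core $r<R$, the function $W$ is small and oscillates, which gives $k\approx e^{-\frac38R^{4/3}}\cos(\cdot)$ up to powers of $R$. At $r\approx R$ there is a front with slope $sR^{1/3}$. Behind it, $W\approx sR^{4/3}(1-R/r)$ is almost harmonic up to the radius $\ell\approx e^{\frac s4R^{4/3}}$. The far field $r\gtrsim\ell$ requires $k>0$ and $k\approx1/\ell$. These two conditions on $k$ are compatible if $s>3/2$.

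\begin{proof}[Proof of Theorem~\ref{Thm:Profile}]
\textbf{Step 1: The linearized problem.}
In terms of $\tau=\frac34r^{4/3}$ and $Y=(W,\,r^{-1/3}W',\,r^{-2/3}P,\,r^{-3}\Phi)$, system \eqref{sys} reads
\begin{equation}\label{Y}
\frac{dY}{d\tau}=\Big(Y_2,\,Y_3,\,\frac{Y_4}M,\,-Y_2\Big)-\frac1{4\tau}\big(0,\,7Y_2,\,2Y_3,\,9Y_4-3kU\big).
\end{equation}
The linearization at $W=0$, $k=0$ is obtained by setting $U=M=1$ in \eqref{sys} or \eqref{Y}. It is the equation
\begin{equation}\label{lin}
\Delta^2W+rW'=k\qquad(r>0).
\end{equation}
We regard $k$ as part of the solution and ignore additive constants in $W$. Integrating from the origin, we see that the solutions of \eqref{lin} are parametrized by $(g_0,\Phi_0,P_0,k)\in\R^4$, where
\begin{equation}\label{origin}
g=g_0+O(r^2),\qquad\Phi=\Phi_0+O(r^2),\qquad P=-\Phi_0/r+P_0+O(r)\qquad(r\to0).
\end{equation}
We call a solution \emph{regular} if $g_0=\Phi_0=0$. Lemma~\ref{Lem:ODE}, applied to $(Y_2,Y_3,Y_4)$, gives
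\begin{equation}\label{WKB}
Y=\re\big(\zeta E(\tau)\mathbf e\big)+o(|E(\tau)|)\quad(\tau\to\infty),\qquad E(\tau)=\tau^{-3/2}e^{\omega\tau},\quad\mathbf e=(1,\omega,\omega^2,-1).
\end{equation}
The number $\zeta\in\mathbb C$ depends real-linearly on the solution. It vanishes if and only if the solution is \emph{tempered}, that is, polynomially bounded at infinity.

By \eqref{origin}, a tempered solution satisfies
\[
\Delta^2W+y\cdot\nabla W=k+4\pi(g_0\Delta\delta_0+\Phi_0\delta_0)
\]
as a tempered distribution on $\R^3$, where $\delta_0$ is the Dirac mass. Let $\mathcal K$ be the Schwartz function with Fourier transform $e^{-|\cdot|^4/4}$. Then $\Delta^2\mathcal K=\Div(y\mathcal K)$ and $\int\mathcal K=1$. Testing with $\mathcal K$ yields
\begin{equation}\label{kout}
k=c_*g_0-4\pi\mathcal K(0)\Phi_0,\qquad c_*\coloneqq-4\pi\Delta\mathcal K(0)>0 .
\end{equation}
If the solution is also regular, then $k=0$. Away from the origin, its Fourier transform is then a multiple of $|\cdot|^{-3}e^{|\cdot|^4/4}$, and hence zero. So $W$ is a polynomial, and its terms of highest degree show that it is constant. We draw two conclusions.
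\begin{enumerate}[label=(\alph*),leftmargin=*]
\item On regular solutions, $(P_0,k)\mapsto\zeta$ is an isomorphism from $\R^2$ to $\mathbb C$. In particular, $k=\re(c_0\zeta)$ for some $c_0\ne0$.
\item The tempered solutions are parametrized by $(g_0,\Phi_0)$. By \eqref{origin}, they are also parametrized by $(g,\Phi)(\xi_0)$ for every small $\xi_0>0$. If $|\Phi(\xi_0)|\le2\xi_0^2g(\xi_0)$, then \eqref{origin} and \eqref{kout} give $k=(c_*+O(\xi_0^2))g(\xi_0)$ and $|P(\xi_0)|\le Cg(\xi_0)$, with $C$ independent of $\xi_0$.
\end{enumerate}

\medskip
\textbf{Step 2: The far field.}
We prove the following claim. \emph{There is $C_1>0$ such that, for every small $\xi_0>0$, there is $\epsilon_0>0$ with the following property. For $\eps\le1$, $0<\tilde g\le\epsilon_0$ and $|\tilde\Phi|\le2\xi_0^2\tilde g$, there are numbers $k^+$ and $P^+$, continuous in $(\tilde g,\tilde\Phi)$, with
\begin{equation}\label{far}
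|k^+-c_*\tilde g|\le\tfrac14c_*\tilde g,\qquad|P^+|\le C_1\tilde g,
\end{equation}
such that the solution of \eqref{sys} with $k=k^+$ and $(W,g,P,\Phi)(\xi_0)=(0,\tilde g,P^+,\tilde\Phi)$ exists on $[\xi_0,\infty)$, has $U>0$, and satisfies \eqref{symbol} there.}

We use the quantities
\[
\xi=rM^{-1/4},\qquad Z_1=\frac{rW'}U,\qquad Z_2=\frac{r^2P}U,\qquad Z_3=\frac{r\Phi}{MU},
\]
which are invariant under \eqref{scaling}. With $D=r\partial_r$, system \eqref{sys} becomes
\begin{align*}
D\xi&=\xi(1-Z_1/4),& DZ_1&=Z_2-Z_1-\eps Z_1^2,\\
DZ_2&=Z_3+(2-\eps Z_1)Z_2,& DZ_3&=\big(1-(1+\eps)Z_1\big)Z_3+\xi^4(k-Z_1).
\end{align*}
In this step only, let $\tau=\frac34\xi^{4/3}$ be the independent variable. For $X=(Z_1-k,\ \xi^{-4/3}Z_2,\ \xi^{-8/3}Z_3)$ we obtain
\begin{equation}\label{X}
\frac{dX}{d\tau}=\Big(1-\frac{X_1+k}4\Big)^{-1}BX+\frac1\tau\mathcal F(X,k,\eps),
\end{equation}
where $\mathcal F$ is smooth near $(X,k)=0$ and $\mathcal F(0,0,\eps)=0$.

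Consider \eqref{X} for $\xi\ge\xi_0$ in the Banach space of $C^1$ functions for which $\tau X$ and $\tau X'$ are bounded. It defines a smooth map of $(X,k)$ near zero, with values in the continuous functions that are $O(1/\tau)$. Its linearization at zero is \eqref{lin}, written in the variables $(rW'-k,\,r^{2/3}P,\,r^{-5/3}\Phi)$. By Lemma~\ref{Lem:ODE}(i), the linearization is surjective, and its kernel consists of the tempered solutions. By (b), it becomes an isomorphism once the values $Z_1(\xi_0)=\tilde g/\xi_0$ and $Z_3(\xi_0)=\xi_0\tilde\Phi$ are prescribed. The implicit function theorem now provides a small solution $(X,k^+)$, uniformly for $\eps\in[0,1]$. We set $P^+=Z_2(\xi_0)/\xi_0^2$. Then (b) implies \eqref{far} if $\epsilon_0$ is small.

We recover $r$ and $U>0$ from $D\xi=\xi(1-Z_1/4)$ and $D\ln U=\eps Z_1$, with $r=\xi_0$ and $U=1$ at $\xi=\xi_0$. Since $Z_1-k=O(\xi^{-4/3})$, the function $r^{-\eps k}U$ has a positive limit. Differentiating \eqref{X} repeatedly and applying Lemma~\ref{Lem:ODE}(i), we find $d^iX/d\tau^i=O(\tau^{-1-i})$ for all $i$. Thus all $D^iZ_1$ are bounded, which gives \eqref{symbol}.

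\medskip
\textbf{Step 3: The core and the front.}
Let $\Lambda\ge1$ be a constant to be fixed in Step~4, and let $\vt_a$, $\vt_b$ and $x_1$ be given by Lemma~\ref{Lem:Front}. Let $j$ be a large integer, and assume that
\begin{equation}\label{eps}
0<\eps\le j^{-3}.
\end{equation}
All limits below are taken as $j\to\infty$ and are uniform in the remaining parameters. For $\vt\in[\vt_a,\vt_b]$ and $\eta\in[0,\pi]$, we define $\tau_0\asymp j$ and $\zeta$ by
\[
\tfrac{\sqrt3}2\tau_0=2\pi j+\vt+\arg c_0+\eta,\qquad\zeta=e^{i\vt}/E(\tau_0).
\]
Let $(P_0,k^{\rm in})$ correspond to $\zeta$ as in (a). Then
\begin{equation}\label{kin}
k^{\rm in}=|c_0|\,\tau_0^{3/2}e^{-\tau_0/2}\cos\eta .
\end{equation}
Let $Y^{\rm in}$ describe the solution of \eqref{sys} with $k=k^{\rm in}$ that is smooth at the origin of $\R^3$ and has $W(0)=0$, $P(0)=P_0$. It is obtained by integrating \eqref{sys} from $r=0$. Let $Y^{\rm lin}$ be the corresponding solution of \eqref{lin}.

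Put $e(\tau)=|\zeta E(\tau)|$. Then $|Y^{\rm lin}|+|k^{\rm in}|\le Ce$ for $\tau\ge1$, and $Y^{\rm in}(1)=Y^{\rm lin}(1)+O(|\zeta|^2)$. The nonlinear terms in \eqref{Y} are $O(|Y|^2+|k||Y|)$. For $1\le\tau'\le\tau$, the propagator of the homogeneous linear system is bounded by $Ce^{\frac35(\tau-\tau')}$, whereas $e(\tau')^2\le Ce^{-\frac45(\tau-\tau')}e(\tau)^2$. Duhamel's formula and a continuity argument therefore give
\[
|Y^{\rm in}(\tau)-Y^{\rm lin}(\tau)|\le Ce(\tau)^2,
\]
as long as $e$ stays below a small absolute constant.

In the variable $x=\tau-\tau_0$, we have $e\to e^{x/2}$ locally uniformly. By \eqref{Y} and \eqref{WKB}, every limit of $Y^{\rm in}$ solves
\[
Y'=(Y_2,\,Y_3,\,Y_4e^{-Y_1},\,-Y_2),\qquad Y=\re(e^{i\vt+\omega x}\mathbf e)+O(e^x)\quad(x\to-\infty).
\]
The sum $Y_1+Y_4$ is constant and hence zero. Thus $Y_1$ is the solution $W_\vt$ of \eqref{front} from Appendix~\ref{App:Front}. By continuous dependence,
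\begin{equation}\label{inner}
Y^{\rm in}(\tau_0+x)-(W_\vt,W_\vt',W_\vt'',-W_\vt)(x)\to0\qquad\text{locally uniformly in }x\in\R .
\end{equation}
Let $r_1\asymp j^{3/4}$ be the radius corresponding to $\tau_0+x_1$, and let $(W_1,a,P^{\rm in},\Phi_1)$ be the value of $(W,g,P,\Phi)$ at $r_1$. These quantities are continuous in $(\vt,\eta)$. For large $j$, \eqref{inner} and Lemma~\ref{Lem:Front} yield
\begin{equation}\label{data}
\Lambda\le W_1\le C_\Lambda,\qquad1.57\le a\,r_1^{-7/3}\le C_\Lambda,\qquad|\Phi_1|\le2r_1^3W_1 .
\end{equation}

\medskip
\textbf{Step 4: The matching map.}
We define a map on the closed convex set
\[
\mathcal C=[\vt_a,\vt_b]\times[0,\pi]\times[c_*/2,\,2c_*]\times\{\hat g\in C([0,1]):|\hat g-1|\le0.01\}.
\]
Given $(\vt,\eta,\hat k,\hat g)\in\mathcal C$, we set
\[
g(r)=a\,\hat g(r_1/r),\qquad W(r)=W_1+\int_{r_1}^r\frac{g(s)}{s^2}\,ds\qquad(r\ge r_1).
\]
Since $0\le W\le C_\Lambda j$, \eqref{eps} implies $U=1+o(1)$ and $M=e^W(1+o(1))$. On $[r_1^3,\infty)$, the oscillation of $W$ is $o(1)$, and $r^4/M$ increases from a value $o(1)$ to infinity. Hence there is a unique $r_2>r_1^3$, depending continuously on the data, with
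\[
r_2=\xi_0\ell,\qquad\ell^4=M(r_2).
\]
By \eqref{data}, $W(r_2)\ge0.99\cdot1.57\cdot\frac43\tau_0\,(1+o(1))$. As $0.99\cdot1.57/3>0.518$, we arrive at the key inequality
\begin{equation}\label{race}
\ell\ge e^{0.51\tau_0}.
\end{equation}
Next, we put
\[
k=\frac{\hat ka}\ell,\qquad\Phi(r)=\Phi_1+\int_{r_1}^r\big(ks^2U-sg\big)\,ds .
\]
For small $\xi_0$ and large $j$, it follows from \eqref{data} and $sg=s^3W'$ that
\begin{equation}\label{flux}
|\Phi|\le3r^3W\ \text{ on }[r_1,r_1^3],\qquad|\Phi|\le ar^2\ \text{ on }[r_1^3,r_2].
\end{equation}
With $U_2=U(r_2)$, the scaling \eqref{scaling} turns the values at $r_2$ into the values
\[
\tilde g=\frac{g(r_2)}{U_2\ell},\qquad\tilde\Phi=\frac{\Phi(r_2)}{U_2\ell^3}
\]
at $\xi_0$. By \eqref{race} and \eqref{flux}, they are admissible in Step~2, which gives numbers $k^+$ and $P^+$. We define
\[
P(r)=\frac{U_2P^+}{\ell^2}-\int_r^{r_2}\frac{\Phi}{s^2M}\,ds,\qquad
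\hat g^{\rm new}\Big(\frac{r_1}r\Big)=1+\frac1a\int_{r_1}^{\min\{r,r_2\}}s^2P\,ds,\qquad
\hat k^{\rm new}=\frac{\ell k^+}a .
\]
Finally, $\vt^{\rm new}$ is the point of $[\vt_a,\vt_b]$ closest to $\vt+P^{\rm in}-P(r_1)$, and $\eta^{\rm new}$ is the point of $[0,\pi]$ closest to $\eta+k^{\rm in}-k$.

We check that the new quadruple belongs to $\mathcal C$. By \eqref{far}, we have $\hat k^{\rm new}\in[c_*/2,2c_*]$ and
\[
|\hat g^{\rm new}-1|\le C\xi_0^3+\frac1a\int_{r_1}^{r_2}\frac{(s^3-r_1^3)\,|\Phi|}{s^2M}\,ds .
\]
Here and in the rest of this step, $C$ does not depend on $\xi_0$ or $\Lambda$. We split the integral into three parts and use \eqref{flux}.
\begin{itemize}[leftmargin=*]
\item On $[r_1,2r_1]$, we have $W'\ge a/(5r_1^2)$. Taking $W$ as the variable of integration and using $a\ge r_1^{7/3}$, we bound this part by
\[
C\frac{r_1^7}{a^2}\int_{W_1}^\infty(W-W_1)We^{-W}\,dW\le Ca\,\Lambda e^{-\Lambda}.
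\]
\item On $[2r_1,r_1^3]$, the function $M$ is exponentially large in $j$, so this part is $o(1)$.
\item On $[r_1^3,r_2]$, we have $M=\ell^4(1+o(1))$, so this part is at most $Ca\xi_0^4$.
\end{itemize}
Thus $|\hat g^{\rm new}-1|\le C(\xi_0^3+\Lambda e^{-\Lambda})+o(1)$. We fix $\xi_0$ small and $\Lambda$ large, so that this is at most $0.01$ for large $j$. The same splitting shows that
\begin{equation}\label{Pbound}
|P(r_1)|\le Cr_1^{2/3}.
\end{equation}

For fixed $j$, the map is continuous. The radii $r_2$ are bounded on $\mathcal C$, so the functions $\hat g^{\rm new}$ are uniformly Lipschitz continuous. By Schauder's theorem, there is a fixed point.

\medskip
\textbf{Step 5: Conclusion.}
At a fixed point, $(W,g,P,\Phi)$ solves \eqref{sys} on $[r_1,r_2]$, and $k=k^+$. By Step~2 and \eqref{scaling}, it extends to a solution on $[r_1,\infty)$ that satisfies \eqref{symbol}. At $r_1$, the values of $W$, $g$ and $\Phi$ agree with those of the inner solution. It remains to show that $k=k^{\rm in}$ and $P(r_1)=P^{\rm in}$ if $j$ is large.

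By \eqref{race}, we have $0<k\le2c_*ae^{-0.51\tau_0}=o(e^{-\tau_0/2})$. In view of \eqref{kin}, this implies $k^{\rm in}>k$ if $\eta=0$, and $k^{\rm in}<k$ if $\eta=\pi$. Neither is compatible with $\eta^{\rm new}=\eta$. Hence $0<\eta<\pi$, and therefore $k^{\rm in}=k$.

Suppose that, along a sequence $j\to\infty$, there are fixed points with $\vt=\vt_a$. Then $P^{\rm in}\le P(r_1)$. By \eqref{Y}, \eqref{inner} and \eqref{Pbound}, a subsequence of the outer solutions converges, locally uniformly in $x\ge x_1$, to a solution $\widehat W$ of \eqref{front}. It has the same value and slope at $x_1$ as $W_{\vt_a}$, and $W_{\vt_a}''(x_1)\le\widehat W''(x_1)$. Since $|\hat g-1|\le0.01$, the slope $\widehat W'$ lies between two positive constants. This contradicts Lemma~\ref{Lem:Front}. The case $\vt=\vt_b$, in which $P^{\rm in}\ge P(r_1)$, is excluded in the same way. Hence $\vt_a<\vt<\vt_b$, and therefore $P^{\rm in}=P(r_1)$.

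We have found a smooth positive solution of \eqref{profile}--\eqref{symbol} with $0<k<1$, for one fixed large $j$ and every $\eps$ as in \eqref{eps}. So we may take $n_0=j^3$. Since $\lambda'=-\lambda^{k-3}$, the function \eqref{ustar} solves \eqref{TF}.
\end{proof}

\section{Formation of pure phases}\label{Sec:Blowup}

We may assume that $x_0=0$ and, after rescaling time, that $b(0)=1$. The singular time will be $t=0$. Put $\varrho(x,t)=|x|+\lambda(t)$. By \eqref{symbol} and \eqref{TF},
\begin{equation}\label{ubounds}
u_*\asymp\varrho^\kappa,\qquad|\nabla^iu_*|\le C_i\varrho^{\kappa-i},\qquad|\partial_tu_*|\le C\varrho^{\kappa-z}.
\end{equation}
For $\gamma\in(\kappa,2\kappa)$ and a space-time domain $Q$, let $\cY(Q)$ and $\cX(Q)$ be the spaces with the norms
\[
\|f\|_{\cY}=\big\|\varrho^{\,z-\gamma-\frac{3+z}8}f\big\|_{L^8(Q)},\qquad
\|\varphi\|_{\cX}=\|\partial_t\varphi\|_\cY+\sum_{i=0}^4\|\varrho^{i-z}\nabla^i\varphi\|_\cY .
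\]
We fix $\gamma$ as in Lemma~\ref{Lem:Inverse}. That lemma provides a bounded right inverse $\cS_0$, on $\R^3\times(-\infty,0)$, of the linearized thin-film operator
\[
\cP_0\varphi=\partial_t\varphi+\Div\big(u_*^n\nabla\Delta\varphi+nu_*^{n-1}\varphi\nabla\Delta u_*\big).
\]
From now on, $Q=\Om\times(-T_0,0)$. Rescaling the regions where $\varrho\asymp2^{-j}$ by $(x,t)\mapsto(2^jx,2^{jz}t)$ and using Lemma~\ref{Lem:Par}, we obtain
\begin{equation}\label{embed}
|\nabla^i\varphi|\le C\|\varphi\|_\cX\,\varrho^{\gamma-i}\qquad(0\le i\le3).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm:CH}]
For $u=1-\phi$, problem \eqref{CH} reads
\[
\cN(u)\coloneqq\partial_tu+\Div\big(u^nb(u)\nabla\Delta u-h(u)\nabla u\big)=0,\qquad\deln u=\deln\Delta u=0 .
\]

\textbf{Step 1: An approximate solution.}
We multiply $\bar\phi$ by a factor slightly less than one and apply the Neumann heat semigroup for a short time. Thus we may assume that $\bar u=1-\bar\phi$ is smooth, takes values in $(0,2)$, and satisfies the boundary conditions. For small $\delta_1>0$ and $T_0>0$, let
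\[
u_a=\chi(|x|/\delta_1)\,u_*+\big(1-\chi(|x|/\delta_1)\big)\,\bar u\qquad\text{on }Q .
\]
Then $u_a\asymp\varrho^\kappa$ and $\sup u_a<2$. By \eqref{ubounds}, $\|u_a(t)-\bar u\|_{H^1(\Om)}\le C\delta_1^{1/2}$, and we fix $\delta_1$ so that this is less than $\delta/2$.

Since $b(u)=1+O(u)$ and $z-2>\kappa$, \eqref{ubounds} and \ref{A3} give $|\cN(u_a)|\le C\varrho^{2\kappa-z}$. As $\gamma<2\kappa$, it follows that $\cN(u_a)\in\cY$. Let $\cX_N\subset\cX$ be the subspace defined by $\deln\varphi=\deln\Delta\varphi=0$. No initial condition is imposed. As $\gamma>\kappa$, \eqref{embed} shows that $\varphi\mapsto\cN(u_a+\varphi)$ is a $C^1$ map from a neighborhood of zero in $\cX_N$ to $\cY$. Let $\cP$ be its derivative at zero. For $|x|<\delta_1$, the coefficients of the derivatives of order $i$ in $\cP-\cP_0$ are $O(\varrho^{\kappa+i-z})$.

\medskip
\textbf{Step 2: The range of $\cP$ is closed and has finite codimension.}
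For small $\delta_2>0$ and $i=0,1,2$, let
\[
\chi_i(x,t)=\chi\Big(\frac{|x|}{4^i\delta_2}\Big)\,\chi\Big(\frac{|t|}{(4^i\delta_2)^z}\Big).
\]
We modify the coefficients of $\cP$ inside the set $\{\chi_0=1\}$ so that Lemma~\ref{Lem:Par} applies, and we denote the resulting solution operator by $\cS_1$. Define $\cS:\cY\to\cX_N$ by
\[
\cS f=\chi_2\,\cS_0(\chi_1f)+(1-\chi_0)\,\cS_1\big((1-\chi_1)f\big).
\]
Then
\[
\cP\cS f=f+(\cP-\cP_0)\,\chi_2\cS_0(\chi_1f)+[\cP_0,\chi_2]\,\cS_0(\chi_1f)-[\cP,\chi_0]\,\cS_1\big((1-\chi_1)f\big).
\]
Multiplication by $\chi_2$ is bounded on $\cX$, uniformly in $\delta_2$. Hence the second term on the right has norm at most $C\delta_2^\kappa\|f\|_\cY\le\frac12\|f\|_\cY$ if $\delta_2$ is small. The two commutators contain only spatial derivatives of order at most three, and they are supported away from $(0,0)$. So the last two terms are compact operators of $f$. Thus $\cP\cS$ is a Fredholm operator, which proves the assertion.

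\medskip
\textbf{Step 3: An exact solution.}
The functions that vanish for $t$ near $0$ are dense in $\cY$. By Step~2, we therefore find $T_1>0$ and a finite-dimensional space $\mathcal Z\subset\cY$ of functions vanishing for $t>-T_1$ such that $\cP\cX_N+\mathcal Z=\cY$. By the theorem of Graves, the map
\[
(\varphi,f)\mapsto\cN(u_a+\varphi)+f
\]
sends every neighborhood of zero in $\cX_N\times\mathcal Z$ onto a neighborhood of $\cN(u_a)$. As $T\to0$, we have $\mathbf 1_{\{t<-2T\}}\cN(u_a)\to\cN(u_a)$ in $\cY$. Consequently, for small $T$, there is an arbitrarily small $\varphi\in\cX_N$ such that $u=u_a+\varphi$ satisfies $\cN(u)=0$ on $\Om\times(-2T,0)$.

By \eqref{embed}, we have $u\asymp\varrho^\kappa$, $\sup u<2$ and $\|u(-T)-\bar u\|_{H^1(\Om)}<\delta$. Moreover, $u=u_*(1+O(\varrho^{\gamma-\kappa}))$ near $(0,0)$. On compact subintervals of $(-2T,0)$, the equation is uniformly parabolic with H\"older continuous coefficients, so $u$ is smooth by Schauder theory. Hence $\phi(\cdot,t)=1-u(\cdot,t-T)$ is the desired solution. Finally, \eqref{rate} forces $u$ to vary by a multiple of $\lambda^\kappa$ over a distance comparable to $\lambda$. Since $\kappa<1$, the gradient blows up.
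\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:NSCH}]
We look for a radial function $\phi$, a function $\psi$ depending only on time, and $\bv=0$, $\bw=0$. Then $\mu\nabla\phi$ is a gradient, so \eqref{NS1} and \eqref{NS2} hold with suitable pressures. With the convention $1/\infty=0$, the remaining equations are $\cN(1-\phi)=0$ and $\mathcal B=0$, where
\[
\mathcal B=\Big(\deln\phi-\frac{\alpha\psi-\phi}K,\ \ \deln\mu-\frac{\beta\theta-\mu}{Lm(\phi)},\ \ \psi'+\beta\,\frac{\beta\theta-\mu}L\Big)\Big|_\Ga,\qquad\theta=G'(\psi)+\alpha\,\frac{\alpha\psi-\phi}K .
\]
We take $\bar\phi=0$ in Step~1 above and write $\phi=1-u_a-\varphi$. The unknown $(\varphi,\psi)$ lies in $\cX_{\rm rad}\times W^{1,8}(-T_0,0)$, where $\cX_{\rm rad}$ consists of the radial functions in $\cX$. By Lemma~\ref{Lem:Par}, and since $s_3>\frac18$, $\mathcal B$ is a $C^1$ map near zero with values in
\[
\mathcal T=W^{s_1,8}(-T_0,0)\times W^{s_3,8}(-T_0,0)\times L^8(-T_0,0).
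\]
Moreover, $\mathcal B(0)=0$, because $F'(0)=G'(0)=0$.

The derivative $\mathcal B'(0)$ differs from $\mathcal B_0(\varphi,\psi)=(-\deln\varphi,\deln\Delta\varphi,\psi')$ by a compact operator, since the other terms have more regularity in time than is required in $\mathcal T$. Both $\mathcal B_0$ and $\mathcal B'(0)$ are surjective. Indeed, we may prescribe $\varphi=\Delta\varphi=0$ on $\Ga$ and then determine $\psi$, $\deln\varphi$ and $\deln\Delta\varphi$ from the third, first and second component, in this order. Lemma~\ref{Lem:Par} provides a function $\varphi$ with these traces.

The operator $\cS$ preserves radial symmetry. Hence Step~2 shows that $(\cP,\mathcal B_0)$ has closed range of finite codimension in $\cY_{\rm rad}\times\mathcal T$. The same is then true for its compact perturbation $(\cP,\mathcal B'(0))$. As $\mathcal B'(0)$ is surjective, a complement of the range can be chosen of the form $\mathcal Z\times\{0\}$, with $\mathcal Z$ as in Step~3. The argument of Step~3 now gives a small pair $(\varphi,\psi)$ with $\mathcal B=0$ and $\cN(u_a+\varphi)=0$ for $-2T<t<0$. Smoothness and \eqref{rate} follow as before.
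\end{proof}

\appendix

\section{On the traveling wave equation}\label{App:Front}

We study the equation
\begin{equation}\label{front}
W'''=-We^{-W}.
\end{equation}
Its linearization at zero has the eigenvalues $-1,\omega,\bar\omega$. By variation of constants from $x=-\infty$, for each $\vt\in\R$ there is a unique solution $W_\vt$ with
\[
(W_\vt,W_\vt',W_\vt'')=\re\big(e^{i\vt+\omega x}(1,\omega,\omega^2)\big)+O(e^x)\qquad(x\to-\infty).
\]
It depends continuously on $\vt$. It is also global: since $W'''\ge-1/e$, the function $W$ is bounded below on bounded intervals, and so the right-hand side of \eqref{front} is bounded there.

\begin{lemma}\label{Lem:Front}
For every $\Lambda>0$, there are $\vt_a<\vt_b$ and $x_1\in\R$ such that
\[
W_\vt(x_1)>\Lambda,\qquad W_\vt'(x_1)>1.58\qquad\text{for all }\vt\in[\vt_a,\vt_b],
\]
and such that the following holds. Let $\widehat W$ solve \eqref{front} on $[x_1,\infty)$, with $\widehat W'$ between two positive constants and with the same value and slope at $x_1$ as $W_\vt$. Then $W_\vt''(x_1)>\widehat W''(x_1)$ if $\vt=\vt_a$, and $W_\vt''(x_1)<\widehat W''(x_1)$ if $\vt=\vt_b$.
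\end{lemma}

\begin{proof}
\textbf{Step 1: Three types of excursions.}
Along $W=W_\vt$, the function
\[
H=W'W''+1-(1+W)e^{-W}
\]
satisfies $H'=(W'')^2$ and $H(-\infty)=0$. Hence $H>0$. In particular, $W'W''>0$ at every zero of $W$. We call a zero with $W'>0$ an upcrossing. After an upcrossing, $W''$ decreases as long as $W>0$, and there are three possibilities:
\begin{itemize}[leftmargin=3em]
\item[$(-)$] $W''$ becomes negative, so that $W$ returns to zero;
\item[$(0)$] $W''$ decreases to zero as $x\to\infty$;
\item[$(+)$] $W''$ decreases to a positive limit.
\end{itemize}
While $W$, $W'$ and $W''$ are positive, the remaining decrease of $W''$ is at most $(1+W)e^{-W}/W'$. It follows that type $(+)$ occurs if and only if $H>1$ at some point of the excursion. Thus $(-)$ and $(+)$ are stable under small changes of $\vt$.

For type $(0)$, we have $W\to\infty$, and $W''$ decays exponentially. So $W'$ increases to a finite limit $s$, and $H\to1$. Regarding $W'$ and $W''$ as functions of $W\ge0$, we find
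\[
W''=\int_W^\infty\frac{ye^{-y}}{W'(y)}\,dy\ge\frac{(1+W)e^{-W}}s,\qquad\frac{s^2}2>\int_0^\infty W''\,dW\ge\frac2s .
\]
Therefore
\begin{equation}\label{slope}
s>4^{1/3}>1.58 .
\end{equation}

\textbf{Step 2: Negative excursions.}
After type $(-)$, the solution enters $\{W<0\}$ with $W'<0$, and there $W'''>0$. If $W''$ stayed nonpositive, then $W\to-\infty$ and $W'''\to\infty$, which is absurd. So $W''$ becomes positive, and another upcrossing follows.

Let $x_m$ be the minimum point of this negative excursion. If $H\ge H_0>0$ at its beginning, then $W(x_m)\le-c$ for some $c=c(H_0)>0$. We claim that $H$ increases by at least $c^2/12$ during the excursion. Otherwise $|W'|\le c/2$ and $W\le-c/2$ on $[x_m,x_m+1]$. Then $W''(x)\ge\frac c2(x-x_m)$ on this interval, and hence $\int_{x_m}^{x_m+1}(W'')^2\ge c^2/12$, a contradiction. As $H\le1$ on excursions of type $(-)$, every $W_\vt$ has a last upcrossing.

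\textbf{Step 3: Choice of $\vt_a$ and $\vt_b$.}
We label the upcrossings by consecutive integers $i$ in such a way that the $i$-th one is located at $\frac2{\sqrt3}(2\pi i-\frac\pi2-\vt)+o(1)$ as $i\to-\infty$. Let $N(\vt)$ be the last label. Since all zeros are simple, $N$ is lower semicontinuous. Moreover, $N(\vt+2\pi)=N(\vt)+1$. Hence the open set $\{N\ge0\}$ has a component $(\vt_0,\infty)$ with $\vt_0\in\R$. For $\vt>\vt_0$, the \emph{type of $\vt$} refers to the excursion after the upcrossing with label $0$. Large values of $\vt$ have type $(-)$.

We show that values slightly larger than $\vt_0$ have type $(+)$. We have $i\coloneqq N(\vt_0)<0$. The last excursion of $W_{\vt_0}$ is of type $(0)$, because type $(+)$ would make $N$ locally constant. So $H\to1$ along it. For $\vt$ slightly larger than $\vt_0$, the $i$-th excursion is of type $(-)$, and $H$ is close to $1$ at its end. By Step~2, $H>1$ at the next upcrossing. That upcrossing is therefore the last one, and it is followed by type $(+)$. As $N(\vt)\ge0$, its label is $0$.

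Let $\vt_2$ be the infimum of the values of type $(-)$, and let $\vt_1\le\vt_2$ be the supremum of the values of type $(+)$ below $\vt_2$. All $\vt\in[\vt_1,\vt_2]$ have type $(0)$. By \eqref{slope} and compactness, there is $x_1$ such that, for all these $\vt$, we have $W_\vt(x_1)>\Lambda$, $W_\vt'(x_1)>1.58$, and $W_\vt''>0$ from the upcrossing up to $x_1$. These properties persist in a neighborhood of $[\vt_1,\vt_2]$. In this neighborhood, we choose $\vt_a<\vt_1$ of type $(+)$ and $\vt_b>\vt_2$ of type $(-)$.

\textbf{Step 4: Comparison.}
The function $\widehat W''$ is decreasing and $\widehat W'$ is bounded, so $\widehat W''$ decreases to zero. As functions of $W>0$, the quantities $y_1=\frac12(W')^2$ and $y_2=W''$ solve
\[
\frac{dy_1}{dW}=y_2,\qquad\frac{dy_2}{dW}=-\frac{We^{-W}}{\sqrt{2y_1}} .
\]
This system is cooperative and thus preserves the componentwise order. If $W_\vt''(x_1)\le\widehat W''(x_1)$, then $\vt$ cannot have type $(+)$. If $W_\vt''(x_1)\ge\widehat W''(x_1)$, then it cannot have type $(-)$. This completes the proof.
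\end{proof}

\section{On the linearized thin-film equation}\label{App:Lin}

We use the notation of Section~\ref{Sec:Blowup} with $Q=\R^3\times(-\infty,0)$.

\begin{lemma}\label{Lem:Inverse}
There is $\gamma\in(\kappa,2\kappa)$ such that $\cP_0:\cX\to\cY$ has a bounded linear right inverse $\cS_0$. It preserves radial symmetry.
\end{lemma}

\begin{proof}
\textbf{Step 1: An exponential dichotomy.}
Let $y=x/\lambda$, $s=-\ln\lambda$ and $\varphi(x,t)=V(y,s)$. Then $\cP_0\varphi=f$ becomes
\[
\partial_sV=\mathcal AV+\lambda^zf,\qquad\mathcal AV=-y\cdot\nabla V-\Div\big(U^n\nabla\Delta V+nU^{n-1}V\nabla\Delta U\big).
\]
We work in $\mathcal H=L^2(\R^3,\varpi\,dy)$ with $\varpi=\jp y^{-5}$. Note that $\frac12\Div(y\varpi)=(\frac52\jp y^{-2}-1)\varpi$. An integration by parts shows that, for every $\epsilon>0$,
\[
\int\varpi\jp y^{k-2}|\nabla V|^2\le\epsilon\int\varpi\jp y^k|\Delta V|^2+C_\epsilon\int\varpi\jp y^{k-4}V^2 .
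\]
Together with \eqref{symbol} and $k<2$, this gives
\begin{equation}\label{Garding}
(\mathcal AV,V)_{\mathcal H}+c\int\varpi\jp y^k|\Delta V|^2\le\int\varpi\big(C_0\jp y^{-2}-1\big)V^2 .
\end{equation}
In the variables $(x,t)$ there is no drift term. The same estimates then show that the Cauchy problem is a variational parabolic problem, which is well posed in $\mathcal H$ on compact subintervals of $(-\infty,0)$. Hence $\mathcal A$ and $\mathcal A-C_0\jp y^{-2}$ generate strongly continuous semigroups $S(s)$ and $\widetilde S(s)$ on $\mathcal H$. By \eqref{Garding}, $\|\widetilde S(s)\|\le e^{-s}$.

For $s>0$, the operator $\jp y^{-2}S(s)$ is compact, by interior regularity and Rellich's theorem. By Duhamel's formula, $S(1)-\widetilde S(1)$ is compact as well. Thus the spectrum of $S(1)$ outside the closed disc of radius $e^{-1}$ consists of isolated eigenvalues of finite multiplicity; see \cite[Chapters~IV and~V]{EN}.

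Since $2\kappa<1$, we can choose $\gamma$ and $\epsilon>0$ with $[\gamma-\epsilon,\gamma+\epsilon]\subset(\kappa,2\kappa)$ such that no spectral value of $S(1)$ has modulus in $[e^{-\gamma-\epsilon},e^{-\gamma+\epsilon}]$. Let $\Pi$ be the finite-rank spectral projection for the eigenvalues of larger modulus. Put $\mathcal G(s)=S(s)(I-\Pi)$ for $s>0$ and $\mathcal G(s)=-S(s)\Pi$ for $s<0$. Then
\[
\|\mathcal G(s)\|\le Ce^{-\gamma's}\qquad\text{for }s\in\R\setminus\{0\}\text{ and }\gamma'=\gamma\pm\epsilon .
\]

\textbf{Step 2: Dyadic estimates.}
For $j\in\mathbb Z$, let $D_j=\{2^j\le\varrho<2^{j+1}\}$, and let $|f|_j=(|D_j|^{-1}\int_{D_j}|f|^8)^{1/8}$. The norm of $\cY$ is equivalent to the $\ell^8$-norm of the sequence $2^{j(z-\gamma)}|f|_j$.

Suppose first that $f$ is supported in $D_0$, and let $V=\mathcal G*(\lambda^zf)$, where the convolution is taken in $s$. In the variable $y$, we have $\|f(t)\|_{\mathcal H}\le C\lambda\|f(t)\|_{L^2(dx)}$. Since $\lambda^z\,ds=dt$ and $\gamma'<1$, it follows that
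\[
\|V(s)\|_{\mathcal H}\le C\lambda^{\gamma'}|f|_0\qquad\text{for }\gamma'=\gamma\pm\epsilon .
\]
Consequently, using $z>2$,
\[
2^{-j(3+z)}\int_{\{\varrho<2^{j+2}\}}\varphi^2\,dx\,dt\le C2^{j(2-z)}|f|_0^2\int_0^{2^{j+2}}\lambda^{2\gamma'+z-3}\,d\lambda\le C2^{2j\gamma'}|f|_0^2 .
\]
By \eqref{ubounds}, after rescaling to unit size, $\cP_0$ is uniformly parabolic with smooth coefficients on $D_{j-1}\cup D_j\cup D_{j+1}$, up to $t=0$ and uniformly in $j$. The interior $L^8$-estimates therefore give
\[
2^{jz}|\partial_t\varphi|_j+\sum_{i=0}^42^{ji}|\nabla^i\varphi|_j\le C2^{\gamma j-\epsilon|j|}|f|_0 .
\]
If $f$ is supported in $D_l$, scale invariance yields the same estimate with the right-hand side
\[
C2^{\gamma j-\epsilon|j-l|}\,2^{l(z-\gamma)}|f|_l .
\]
For general $f$, we define $\cS_0f$ as the sum of the solutions corresponding to $f\mathbf 1_{D_l}$, $l\in\mathbb Z$. Young's convolution inequality on $\ell^8(\mathbb Z)$ shows that $\cS_0:\cY\to\cX$ is bounded. The construction commutes with rotations.
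\end{proof}

\footnotesize
\begin{thebibliography}{99}

\bibitem{ADG} H.~Abels, D.~Depner, and H.~Garcke. On an incompressible Navier--Stokes/Cahn--Hilliard system with degenerate mobility. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 30:1175--1190, 2013.

\bibitem{BBD} E.~Beretta, M.~Bertsch, and R.~Dal Passo. Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation. \emph{Arch. Rational Mech. Anal.}, 129:175--200, 1995.

\bibitem{BF} F.~Bernis and A.~Friedman. Higher order nonlinear degenerate parabolic equations. \emph{J. Differential Equations}, 83:179--206, 1990.

\bibitem{BBDK} A.~L. Bertozzi, M.~P. Brenner, T.~F. Dupont, and L.~P. Kadanoff. Singularities and similarities in interface flows. In \emph{Trends and Perspectives in Applied Mathematics}, pages 155--208. Springer, 1994.

\bibitem{BS} A.~L. Bertozzi and M.~Shearer. Existence of undercompressive traveling waves in thin film equations. \emph{SIAM J. Math. Anal.}, 32:194--213, 2000.

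\bibitem{BKO} S.~Boatto, L.~P. Kadanoff, and P.~Olla. Traveling-wave solutions to thin-film equations. \emph{Phys. Rev. E}, 48:4423--4431, 1993.

\bibitem{CTW} S.~J. Chapman, P.~H. Trinh, and T.~P. Witelski. Exponential asymptotics for thin film rupture. \emph{SIAM J. Appl. Math.}, 73:232--253, 2013.

\bibitem{CL} E.~A. Coddington and N.~Levinson. \emph{Theory of Ordinary Differential Equations}. McGraw-Hill, 1955.

\bibitem{CRS} C.~Collot, P.~Rapha\"el, and J.~Szeftel. On the stability of type I blow up for the energy super critical heat equation. \emph{Mem. Amer. Math. Soc.}, 260, 2019.

\bibitem{CGGG} M.~Conti, P.~Galimberti, S.~Gatti, and A.~Giorgini. New results for the Cahn--Hilliard equation with non-degenerate mobility: well-posedness and longtime behavior. \emph{Calc. Var. Partial Differential Equations}, 64, 2025.

\bibitem{CGR} M.~Conti, A.~Giorgini, and G.~Ricchi. Global weak solutions to the Cahn--Hilliard equation with degenerate mobility and singular diffusion. Preprint, arXiv:2608.06371, 2026.

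\bibitem{Co} W.~A. Coppel. \emph{Dichotomies in Stability Theory}. Lecture Notes in Mathematics 629. Springer, 1978.

\bibitem{DGG} R.~Dal Passo, H.~Garcke, and G.~Gr\"un. On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions. \emph{SIAM J. Math. Anal.}, 29:321--342, 1998.

\bibitem{DHP} R.~Denk, M.~Hieber, and J.~Pr\"uss. Optimal $L^p$-$L^q$-estimates for parabolic boundary value problems with inhomogeneous data. \emph{Math. Z.}, 257:193--224, 2007.

\bibitem{EG} C.~M. Elliott and H.~Garcke. On the Cahn--Hilliard equation with degenerate mobility. \emph{SIAM J. Math. Anal.}, 27:404--423, 1996.

\bibitem{EN} K.-J. Engel and R.~Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{GP} M.~Grasselli and A.~Poiatti. Convergence to equilibrium of weak solutions to the Cahn--Hilliard equation with non-degenerate mobility and singular potential. Preprint, arXiv:2510.17296, 2025.

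\bibitem{Gra} L.~M. Graves. Some mapping theorems. \emph{Duke Math. J.}, 17:111--114, 1950.

\bibitem{Gr} G.~Gr\"un. Degenerate parabolic differential equations of fourth order and a plasticity model with non-local hardening. \emph{Z. Anal. Anwendungen}, 14:541--574, 1995.

\bibitem{KS} P.~Knopf and J.~Stange. A thermodynamically consistent model for bulk-surface viscous fluid mixtures: model derivation and mathematical analysis. Preprint, 2025.

\bibitem{LP} S.-O. Londen and H.~Petzeltov\'a. Regularity and separation from potential barriers for the Cahn--Hilliard equation with singular potential. \emph{J. Evol. Equ.}, 18:1381--1393, 2018.

\bibitem{PM} C.~Pesce and A.~M\"unch. How do degenerate mobilities determine singularity formation in Cahn--Hilliard equations? \emph{Multiscale Model. Simul.}, 19:1143--1166, 2021.

\bibitem{SZ} G.~Schimperna and S.~Zelik. Existence of solutions and separation from singularities for a class of fourth order degenerate parabolic equations. \emph{Trans. Amer. Math. Soc.}, 365:3799--3829, 2013.

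\bibitem{St} J.~Stange. Global well-posedness of strong solutions to a bulk-surface Navier--Stokes--Cahn--Hilliard model with non-degenerate mobilities in two dimensions. Preprint, arXiv, November 2025.

\bibitem{TS} E.~O. Tuck and L.~W. Schwartz. A numerical and asymptotic study of some third-order ordinary differential equations relevant to draining and coating flows. \emph{SIAM Rev.}, 32:453--469, 1990.

\bibitem{Zh} Z.~Zheng, M.~A. Fontelos, S.~Shin, M.~C. Dallaston, D.~Tseluiko, S.~Kalliadasis, and H.~A. Stone. Healing capillary films. \emph{J. Fluid Mech.}, 838:404--434, 2018.

\end{thebibliography}

\end{document}
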